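# Compactness of hyperkähler and Einstein manifolds with mean convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** H. Liu proved that hyperkähler triples on a compact 4-manifold converge when their boundary values converge to a framing of positive mean curvature, provided that no class of square −2 has small periods. We remove the hypothesis on −2 classes, allow the manifold to vary, and weaken $H>0$ to $H\ge0$, $H\not\equiv0$. The limit is then a uniquely determined hyperkähler orbifold whose singular points lie in the interior. This follows from a boundary estimate for Einstein manifolds of every dimension, which requires no hypothesis on topology, holonomy or sectional curvature.

## 1. Introduction

Throughout, $n\ge3$, $m=n-1$, and $Y$ is a closed connected $m$-manifold. A *filling* of $Y$ is a compact connected smooth Einstein manifold $(M^n,g)$, $\mathrm{Ric}=\lambda g$, together with an identification $\partial M=Y$. Its *Cauchy data* are the induced metric $h$ and the second fundamental form $A(v,w)=\langle\nabla_v\nu,w\rangle$, where $\nu$ is the outward unit normal. We write $H=\operatorname{tr}_hA$. The Gauss equation
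$$(n-2)\lambda=\mathrm{scal}_h+|A|^2-H^2$$
shows that the Cauchy data determine $\lambda$.

A hyperkähler triple $\boldsymbol\omega$ on a 4-manifold restricts to a closed framing $\boldsymbol\gamma$ of $\Lambda^2T^*Y$. The Cauchy data are explicit expressions in $\boldsymbol\gamma$ and its first derivatives ([FLS], [Liu, Lemma 2.2]). In particular $\boldsymbol\gamma$ has a mean curvature $H_{\boldsymbol\gamma}$.

### Previous results

The best compactness theorem I know of for this problem is the following.

**Theorem** (Liu [Liu, Theorems 1.2 and 1.3]). *Let $\boldsymbol\omega_i$ be hyperkähler triples on a fixed compact 4-manifold $X$. Suppose that their boundary values converge, modulo diffeomorphisms, to a framing with $H_{\boldsymbol\gamma}>0$. Suppose also that $H_2(X,\mathbb Z)$ has no class of square $-2$, or more generally that $|\int_C\boldsymbol\omega_i|\ge a>0$ for all such classes $C$ and all $i$. Then the $\boldsymbol\omega_i$ converge smoothly modulo diffeomorphisms.*

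Without the hypothesis on −2 classes, Liu leaves open whether the boundary injectivity radius is bounded below [Liu, §4.6]. The difficulty is that curvature might concentrate at points approaching the boundary.

The general convergence theorems for manifolds with boundary assume the control that is missing here. Anderson, Katsuda, Kurylev, Lassas and Taylor [AKKLT] assume lower bounds on the interior and boundary injectivity radii. Knox [Kn] treats uniformly mean convex boundaries under a two-sided sectional curvature bound. The works [Wo, YZ, HY] describe Gromov–Hausdorff limits under lower curvature bounds, but do not give smooth control at the boundary.

### New results

An *orbifold filling* is defined like a filling, except that finitely many isolated orbifold points are allowed in the interior.

Let $X$ be a compact length space which, outside a compact set $S$, is a smooth Riemannian manifold with boundary $Y$. We say that fillings $M_i$ *converge to $X$ smoothly away from $S$* if two conditions hold. First, $M_i\to X$ in the Gromov–Hausdorff sense. Second, this convergence is realised on an exhaustion of $X\setminus S$ by embeddings $\psi_i$ into $M_i$, equal to the identity on $Y$, with $\psi_i^*g_i\to g$ in $C^\infty_{\rm loc}(X\setminus S)$. This includes smooth convergence up to the boundary. If $S=\emptyset$, the $\psi_i$ are diffeomorphisms for large $i$.

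**Theorem 1.** *Let $(X_i,\boldsymbol\omega_i)$ be any compact connected hyperkähler 4-manifolds with oriented boundary $Y$. Suppose that $\boldsymbol\omega_i|_Y$ converges smoothly to a framing $\boldsymbol\gamma$ with $H_{\boldsymbol\gamma}\ge0$ and $H_{\boldsymbol\gamma}\not\equiv0$.*

1. *There is a hyperkähler orbifold filling $(X,\boldsymbol\omega)$ with $\boldsymbol\omega|_Y=\boldsymbol\gamma$. It is unique up to isomorphism fixing $Y$.*
2. *The whole sequence $(X_i,\boldsymbol\omega_i)$ converges to $(X,\boldsymbol\omega)$ smoothly away from the orbifold points.*
3. *The convergence is smooth everywhere if and only if $\boldsymbol\gamma$ bounds some smooth compact hyperkähler manifold. This is the case if $|\int_C\boldsymbol\omega_i|\ge a>0$ for all $i$ and all $C\in H_2(X_i,\mathbb Z)$ with $C^2=-2$.*

If $H>0$ and $\mathrm{Ric}\ge0$, the boundary of a compact connected manifold is connected [Liu, Proposition 3.2]. Also, the identifications $\partial X_i=Y$ are arbitrary. So Theorem 1 contains Liu's theorem.

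The main estimate holds in every dimension and for every sign of the Einstein constant.

**Theorem 2.** *Let $(M_i,g_i)$ be fillings of $Y$ whose Cauchy data converge smoothly to $(h,A)$, where $h$ is a metric. Assume that $H\ge0$, and that either $H\not\equiv0$ or $\inf_i\operatorname{vol}(M_i)>0$.*

*Then there are constants $r>0$ and $C_k$, independent of $i$, such that the normal exponential map embeds $Y\times[-r,0]$ in $M_i$, and $|\nabla^k\mathrm{Rm}|\le C_k$ on its image for all $k\ge0$. The metrics induced on $Y\times[-r,0]$ are precompact in $C^\infty$.*

**Theorem 3.** *In Theorem 2, assume that $\mathrm{Ric}_{g_i}\ge0$, $H\ge0$ and $H\not\equiv0$.*

1. *A subsequence converges to a compact space $X$, smoothly away from a compact set $S$. The set $S$ is disjoint from $Y$ and has Hausdorff dimension at most $n-4$.*
2. *If $(h,A)$ are the Cauchy data of a smooth filling $M$, then $M_i$ is diffeomorphic to $M$ for large $i$, and the whole sequence converges smoothly to $M$.*
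3. *If $n=4$, then $(h,A)$ are the Cauchy data of a unique orbifold filling. The whole sequence converges to it smoothly away from the orbifold points.*

These results apply in particular to Calabi–Yau, $G_2$ and $\mathrm{Spin}(7)$ metrics. Applying Theorem 2 to the $G_2$ metrics on $X\times T^3$ of [Liu, §5] gives a uniform collar for the torsion-free hypersymplectic triples of [Liu, Theorem 1.4], with no hypothesis on periods.

### Sharpness

Orbifold points do occur. Domains in shrinking Eguchi–Hanson spaces converge to $B^4/\pm1$, and their boundary framings converge smoothly.

For the hypotheses on $H$, let $\tau$ be a translation of order two of a flat torus $T^m$, and let $f\ge0$ be a smooth $\tau$-invariant function. The flat manifolds
$$M_i=\{(x,t):|t|\le f(x)+1/i\}\big/\big((x,t)\sim(\tau x,-t)\big)$$
all have the same Cauchy data. If $f$ has a zero, they have no uniform collar. The choice $f\equiv0$ shows that $H\ge0$ alone is not enough. A choice of $f\not\equiv0$ that is small in $C^2$ shows that $H\ge0$ cannot be replaced by $H\ge-\varepsilon$, even with a lower volume bound.

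### Method

We attach an exterior collar to $M_i$. This is in the spirit of Wong [Wo], but we keep a two-sided Ricci bound, so that the Cheeger–Naber theorem applies across the boundary. Every blow-up at the boundary is then $\mathbb R^n$ or its quotient by an involution. Related models appear in [Liu, §4.6] and [YZ, HY].

The main step excludes these quotients, and also self-contact of the boundary, by a maximum principle comparing extrinsic and intrinsic distance on $Y$. Such two-point comparisons were used for curve shortening flow in [Hu, AB]. Here the decisive term has the right sign because singularities have codimension at least four.

## 2. Quoted results

A *limit space* is a pointed Gromov–Hausdorff limit $N$ of complete connected $n$-manifolds $(N_i,g_i,x_i)$ without boundary, satisfying $|\mathrm{Ric}|\le\Lambda$ and $\operatorname{vol}B(x_i,1)\ge v>0$. Every such sequence subconverges. The regular set $\mathcal R$ consists of the points that have $\mathbb R^n$ as a tangent cone, and $S=N\setminus\mathcal R$.

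**(F1)** [An2, CC1] Tangent cones are metric cones with vertex at the base point. The set $\mathcal R$ is an open dense $C^{1,\alpha}$ Riemannian manifold, and $\operatorname{vol}(\mathcal R\cap B(z,r))\le Cr^n$ for $r\le1$. If $z_i\to z\in\mathcal R$ and $q<\infty$, there are harmonic charts of fixed size around $z_i$ in which the $g_i$ are bounded in $W^{2,q}$ and subconverge in $C^1$. The convergence is smooth where the $g_i$ are Einstein. If $\sup|\mathrm{Ric}_{g_i}|\to0$, then $\mathcal R$ is smooth and Ricci-flat.

**(F2)** [CC2, §3], [CoN] The set $\mathcal R$ is connected, and its Riemannian distance is the restriction of the distance of $N$.

**(F3)** [ChN] The Hausdorff dimension of $S$ is at most $n-4$. In particular $S=\emptyset$ if $n=3$.

**(F4)** [ChN, An1, BKN] If $n=4$, then $\int_{B(x_i,R)}|\mathrm{Rm}|^2\le C(\Lambda,v,R)$ and $S$ is discrete. On an open set where the approximating metrics are Einstein, $N$ is a smooth Einstein orbifold.

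**(F5)** [Bi, Theorem 4], [AH] Two smooth Einstein metrics with the same Cauchy data agree near the boundary in normal collar coordinates.

We also use that Einstein metrics are real analytic in harmonic coordinates and in geodesic normal coordinates [DK].

## 3. Blow-ups along a collar

**Lemma 4.** *Let $Z$ be a limit space whose regular set $\mathcal R$ is smooth and flat. Then the developing map $D:\widetilde{\mathcal R}\to\mathbb R^n$ of the universal cover preserves distances and has dense open image.*

*Proof.* For an orthonormal frame $e:\mathbb R^n\to T_x\mathcal R$, let $W_e\subset\mathbb R^n$ be the domain of $\exp_x\circ e$. It is open and star-shaped, and $\exp_x\circ e$ is a local isometry on it. For $w\in W_e$, let $F_w(e)$ be the parallel transport of $e$ along $t\mapsto\exp_x(te(w))$, $0\le t\le1$. The map $F_w$ is injective on its domain. It preserves the natural measure on the frame bundle, because in flat charts it is $(x,e)\mapsto(x+e(w),e)$.

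*Claim: for each 2-plane $\Pi\subset\mathbb R^n$, we have $\Pi\subset W_e$ for almost every $e$.*

Fix a compact set $K\subset\mathcal R$ and a radius $R>1$. By (F3), we can cover $S\cap\{d(\cdot,K)\le R\}$ by balls $B(z_k,r_k)$ with $3r_k<\min(1,d(K,S))$ and with $\sum r_k^{n-2}$ arbitrarily small.

Suppose that $e$ lies over $K$ and that $W_e$ does not contain the closed disc of radius $R$ in $\Pi$. Consider the largest open disc in $\Pi\cap W_e$ centred at $0$. Its radius is at least $d(K,S)$. The map $\exp\circ e$ extends to a 1-Lipschitz map from the closed disc to $Z$. By maximality, it sends some boundary point $\xi$ into $S$, and hence into some $B(z_k,r_k)$.

The open disc contains a point $w$ of the square lattice of mesh $r_k$ in $\Pi$ with $|w-\xi|\le2r_k$. Then $F_w(e)$ lies over $B(z_k,3r_k)$. Summing over $k$ and over lattice points, the set of such frames $e$ has measure at most $C\sum_k(R/r_k)^2r_k^n$. This proves the claim.

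Now join $x,x'\in\widetilde{\mathcal R}$ by a broken geodesic. Using a frame $e$ at $x$, develop it to a polygon with vertices $0=w_0,\dots,w_l$. Then $|w_l|=|Dx-Dx'|$. For a frame $e'$ near $e$, the same polygon determines a broken geodesic with endpoints near $x$ and $x'$.

By the claim, we may choose $e'$ so that $W_{e'}$ contains a plane through $0,w_k,w_{k+1}$ for every $k$. The new broken geodesic is then the image of the polygon under $\exp\circ e'$. So its endpoints are joined by a radial geodesic of length $|w_l|$. Letting $e'\to e$ gives $d(x,x')\le|Dx-Dx'|$. The reverse inequality holds because $D$ is a local isometry.

Finally, apply the claim to a countable dense family of planes. This gives a frame $e$ for which $W_e$ is dense. Since $D\circ\exp\circ e$ is the restriction of a Euclidean isometry, $D$ has dense image. ∎

### The setting

For the rest of this section and in §4, we assume the following.

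> The $(N_i,g_i)$ are complete connected $n$-manifolds without boundary, with $|\mathrm{Ric}|\le\Lambda$. The maps $\phi_i:Y\times[0,t_0]\to N_i$ are smooth embeddings, and $\phi_i^*g_i$ converges in $C^1$ to a smooth metric $dt^2+h_t$.

Put $h=h_0$. Identify $Y$ with $\phi_i(Y\times\{0\})$, and let $d_i$ be the distance of $N_i$. Let $\nu_i$ be the unit normal of $Y$ that points **into the collar**. Let $A_i$ and $H_i$ be the second fundamental form and mean curvature with respect to $\nu_i$. They converge uniformly, and we put $H=\lim H_i$.

With base points in $Y$, the collars give a lower volume bound. After passing to a subsequence, $N_i$ converges to a limit space $N$, and $\phi_i$ converges to a map $\iota:Y\times[0,t_0]\to N$. Write $\iota(p)=\iota(p,0)$. Define the *bad set*
$$B=\{p\in Y:\ \iota(p)\in S,\ \text{ or }\ \iota(p)=\iota(q)\text{ for some }q\in Y\setminus\{p\}\}.$$

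Let $y_i\to p$ in $Y$ and $r_i\to0$, possibly along a subsequence. Put $\mathbb H=\mathbb R^m\times(0,\infty)$. In $h$-normal coordinates centred at $p$, define
$$j_i(u,t)=\phi_i(y_i+r_iu,\ r_it).$$
The metrics $r_i^{-2}j_i^*g_i$ converge in $C^1$ to the Euclidean metric on compact subsets of $\overline{\mathbb H}$. So a subsequence of $(N_i,r_i^{-2}g_i,y_i)$ converges to a limit space $Z$, and $j_i$ converges to a 1-Lipschitz map $j:\overline{\mathbb H}\to Z$. We call $(Z,j)$ a *blow-up* at $y_i$ with scale $r_i$.

Since $j_i$ is an embedding, its image contains a ball of definite rescaled radius around $j_i(\xi)$, for each $\xi\in\mathbb H$. Hence $j|_{\mathbb H}$ is an injective local isometry onto an open subset of the regular set of $Z$. By a diagonal argument, every tangent cone of $N$ at $\iota(p)$ is a blow-up with $y_i=p$.

**Lemma 5.** *Every blow-up is of one of the following two types.*

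* *Type I: $Z=\mathbb R^n$, and $j$ is the inclusion.*
* *Type II: $Z=\mathbb R^n/\langle\sigma\rangle$, and $j$ is the restriction of the quotient map. Here*
$$\sigma(u,t)=(\sigma_0u,\,-L-t),\qquad L\ge0,$$
*and $\sigma_0$ is an isometric involution of $\mathbb R^m$. The $(-1)$-eigenspace of the linear part $P$ of $\sigma_0$ has dimension at least $3$.*

*Proof.* The regular set $\mathcal R$ of $Z$ is connected, Ricci-flat and analytic, and it contains the flat open set $j(\mathbb H)$. So it is flat. By Lemma 4, its universal cover is a dense open set $\Omega\subset\mathbb R^n$ with the Euclidean distance. The deck group $\Gamma$ therefore acts by Euclidean isometries.

The map $j|_{\mathbb H}$ has $|\Gamma|$ lifts to $\Omega$. Their images are open half-spaces, and they are pairwise disjoint because $j|_{\mathbb H}$ is injective. There are no three pairwise disjoint open half-spaces in $\mathbb R^n$, so $|\Gamma|\le2$. By (F1) and (F2), $Z$ is the completion of $\Omega/\Gamma$, which is $\mathbb R^n/\Gamma$.

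Normalise one lift to be the inclusion. If $\Gamma=\{1,\sigma\}$, then $\sigma\mathbb H$ is disjoint from $\mathbb H$. So $\sigma\mathbb H=\{t<-L\}$ for some $L\ge0$, and $\sigma$ has the stated form. Its fixed set $\mathrm{Fix}(\sigma_0)\times\{-L/2\}$ is nonempty and misses $\Omega$, so it projects into the singular set. By (F3), $\dim\mathrm{Fix}(\sigma_0)\le n-4=m-3$. ∎

In type II, the quantity $|u-\sigma_0u|$ is unbounded on $\mathbb R^m$, while
$$d_Z\big(j(u,0),\,j(\sigma_0u,0)\big)\le L\quad\text{for all }u.\tag{1}$$

Fix a symmetric function $s$ on $Y\times Y$ that equals the distance of $h$ near the diagonal, and is smooth and positive off the diagonal. Put
$$\mathcal P_i=\{(y,y')\in Y\times Y:\ y\ne y',\ \ d_i(y,y')\le\tfrac12s(y,y')\}.$$
For fixed $i$, the ratio of $d_i$ to the induced intrinsic distance of $Y$ tends to $1$ at the diagonal. So for large $i$ the set $\mathcal P_i$ avoids a neighbourhood of the diagonal, and is compact.

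**Lemma 6.** *A point $p$ lies in $B$ if and only if, along some subsequence, there are pairs $(y_i,y_i')\in\mathcal P_i$ with $y_i\to p$ and $d_i(y_i,y_i')\to0$. In particular, $B$ is closed.*

*Proof.* If $\iota(p)=\iota(q)$ with $q\ne p$, take the pair $(p,q)$. If $\iota(p)$ is singular, a tangent cone there is a blow-up of type II. Choose $u$ with $|u-\sigma_0u|>2L$. By (1), the pairs $(p+r_iu,\ p+r_i\sigma_0u)$ have the required properties.

Conversely, given such pairs, we may assume that $y_i'\to q$. Then $\iota(q)=\iota(p)$, so $p\in B$ if $q\neq p$. If $q=p$, blow up at $y_i$ with scale $s(y_i,y_i')$. We obtain a unit vector $u'$ with $d_Z(j(0,0),j(u',0))\le\frac12$, so the blow-up has type II. By the harmonic charts of (F1), this cannot happen if $\iota(p)$ is regular.

Closedness follows by a diagonal argument. ∎

## 4. The two-point maximum principle

**Proposition 7.** *In the setting of §3, suppose that $H_i\ge0$ on a fixed neighbourhood of $B$ for all large $i$. Then either $B=\emptyset$, or $B=Y$ and $H\equiv0$.*

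*Proof.* Suppose that $B\ne\emptyset$ and that the compact set $K=B\cap\{H=0\}$ is not all of $Y$. Choose a smooth function $f\ge0$, $f\not\equiv0$, that vanishes on $K$. Solve $(-\Delta_h+\Lambda+1)\varphi=f$ on $Y$. Since $Y$ is connected, the strong maximum principle gives
$$\varphi>0\ \text{ on }Y,\qquad \Delta_h\varphi=(\Lambda+1)\varphi\ \text{ on }K.\tag{2}$$

Define
$$G(d,s)=d+d^{3/2}s^{-1/2},\qquad \mu_i=\min_{(y,y')\in\mathcal P_i}\frac{G\big(d_i(y,y'),\,s(y,y')\big)}{\varphi(y)}.$$
By Lemma 6, along a subsequence $\mathcal P_i$ is nonempty and $0<\mu_i\to0$. Let $(y_i,y_i')$ be a minimising pair. We pass to further subsequences freely and often drop the index $i$. Put
$$\ell=d_i(y_i,y_i'),\qquad s=s(y_i,y_i'),\qquad \epsilon=\ell/s\le\tfrac12 .$$
Then
$$\mu\,\varphi(y_i)=\ell\,(1+\epsilon^{1/2}),\tag{3}$$
so $\ell\to0$. We may assume that $y_i\to p$ and $y_i'\to p'$. Both limits lie in $B$ by Lemma 6. Hence $H_i(y_i)\ge0$ and $H_i(y_i')\ge0$ for large $i$.

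**Step 1: $\epsilon\to0$.** Suppose instead that $\epsilon\to\epsilon_0>0$, and blow up at $y_i$ with scale $\ell$. Then $(y_i'-y_i)/\ell\to u'$, where $|u'|=1/\epsilon_0\ge2$ and $d_Z(j(0,0),j(u',0))=1$. So the blow-up has type II, and $1=|\sigma(u',0)|\ge L$.

Choose $u$ with $R:=|u-\sigma_0u|>1/\epsilon_0$. By (1), the pair $(y_i+\ell u,\ y_i+\ell\sigma_0u)$ lies in $\mathcal P_i$ for large $i$. The value of $G/\varphi$ at this pair is at most
$$\ell\,\big(1+R^{-1/2}+o(1)\big)/\varphi(p).$$
By (3), this is less than $\mu$ for large $i$, a contradiction.

So the minimising pair is interior to $\mathcal P_i$. Let $c:[0,\ell]\to N_i$ be a unit speed minimising geodesic from $y_i$ to $y_i'$. Consider any smooth variation of $c$ with endpoints $y(\tau),y'(\tau)\in Y$ and length $\ell(\tau)$. Since $G$ is increasing in $d$,
$$\tau\longmapsto G\big(\ell(\tau),\,s(y(\tau),y'(\tau))\big)-\mu\,\varphi(y(\tau))\quad\text{has a local minimum at }\tau=0.\tag{4}$$
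At $(\ell,s)$ we have
$$G_d=1+\tfrac32\epsilon^{1/2},\quad G_s=-\tfrac12\epsilon^{3/2},\quad G_{dd}=\tfrac34\ell^{-1}\epsilon^{1/2},\quad G_{ds}=-\tfrac34\ell^{-1}\epsilon^{3/2}.$$
Put
$$\theta=\ell+\epsilon^{3/2},\qquad T=\ell^{3/2}s^{-5/2}=\ell^{-1}\epsilon^{5/2}.$$

**Step 2: first variation.** We have $|ds|\le C$, and $\mu\le C\ell$ by (3). The first derivative of (4) therefore shows that the components of $\dot c(0)$ and $\dot c(\ell)$ tangent to $Y$ are $O(\theta)$.

The vector $\dot c(0)$ cannot be close to $+\nu_i$. Indeed, the Christoffel symbols on the collar are bounded, so $t\circ c$ would then increase for a definite time. But $c$ returns to $Y$ at time $\ell\to0$. The same argument applies to the reversed geodesic. Thus
$$\langle\dot c(0),\nu_i\rangle=-1+O(\theta^2),\qquad\langle\dot c(\ell),\nu_i\rangle=1+O(\theta^2).$$

**Step 3: second variation.** Let $E_1,\dots,E_m$ be a parallel orthonormal frame of $\dot c^{\perp}$. By Step 2, there are numbers $\alpha_a,\alpha_a'=O(\theta)$ such that
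$$v_a=E_a(0)+\alpha_a\dot c(0)\in T_{y_i}Y,\qquad v_a'=E_a(\ell)+\alpha_a'\dot c(\ell)\in T_{y_i'}Y.$$
The Gram matrices of $(v_a)$ and $(v_a')$ are $I+O(\theta^2)$.

For each $a$, vary $c$ so that its endpoints follow the geodesics of $(Y,g_i|_Y)$ with initial velocities $v_a$ and $v_a'$. Take the variation field to be $E_a$ plus a multiple of $\dot c$ that is affine along $c$. Write $\ell_a(\tau)$, $s_a(\tau)$ and $\varphi_a(\tau)$ for the resulting functions in (4). Their derivatives below are taken at $\tau=0$.

We have $\ell_a'=\alpha_a'-\alpha_a=O(\theta)$ and $s_a'=O(1)$. The normal part of the variation field is parallel. The endpoint curves have accelerations $-A_i(v_a,v_a)\nu_i$ and $-A_i(v_a',v_a')\nu_i$ in $N_i$. So the second variation formula for length gives
$$\sum_a\ell_a''=-\int_0^\ell\mathrm{Ric}(\dot c,\dot c)-H_i(y_i)-H_i(y_i')+O(\theta^2)\ \le\ \Lambda\ell-H_i(y_i)+C\theta^2 .$$
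By (3), $\mu\sum_a\varphi_a''=\ell\,\Delta_h\varphi(p)/\varphi(p)+o(\ell)$. The second derivatives of (4), summed over $a$, give
$$0\le G_d\sum_a\ell_a''+G_{dd}\sum_a(\ell_a')^2+2G_{ds}\sum_a\ell_a's_a'+\ell^{3/2}\sum_a(s_a^{-1/2})''-\mu\sum_a\varphi_a''.$$
The error terms satisfy
$$\theta^2\le2\ell^2+2\ell\epsilon^{1/2}T,\qquad G_{dd}\,\theta^2\le C(\epsilon^{1/2}\ell+\epsilon T),\qquad |G_{ds}|\,\theta\le\epsilon^{1/4}\sqrt{\ell T}+\epsilon^{1/2}T.$$
All three are $o(\ell+T)$. Since $G_d\ge1$ and $H_i(y_i)\ge0$, we obtain
$$0\le-H_i(y_i)+\ell\Big(\Lambda-\frac{\Delta_h\varphi(p)}{\varphi(p)}\Big)+\ell^{3/2}\sum_a(s_a^{-1/2})''+o(\ell+T).\tag{5}$$

**Step 4: the remaining term.** We claim that
$$\ell^{3/2}\sum_a(s_a^{-1/2})''\le-T+o(\ell+T).\tag{6}$$
If $s$ stays bounded away from $0$, then both the left side and $T$ are $O(\ell^{3/2})$, and (6) holds.

So assume that $s\to0$. Use $h$-normal coordinates at $p=p'$, and regard $v_a$ and $v_a'$ as vectors in $\mathbb R^m$. Blow up at $y_i$ with scale $s$. Then $(y_i'-y_i)/s\to u'$ with $|u'|=1$, and $j(u',0)=j(0,0)$ because $\epsilon\to0$. Hence the blow-up has type II and $\sigma(u',0)=(0,0)$. In particular $(0,0)$ is not fixed by $\sigma$, so $j(0,0)$ is a regular point of $Z$.

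By (F1), there are charts $x_i$ of fixed rescaled size around $y_i$ in which the rescaled metrics converge in $C^1$. After composing with a fixed smooth map, we may assume that the limit chart is the inverse of the quotient map near $(0,0)$. Then $x_i\circ j_i$ converges uniformly to the identity on a closed half-ball around $(0,0)$, and to $\sigma$ on a closed half-ball around $(u',0)$.

These maps are local isometries between metrics bounded in $C^1$. By the transformation law for Christoffel symbols they are bounded in $C^2$, so they converge in $C^1$. The rescaled length of $c$ is $\epsilon\to0$, so parallel transport along $c$ tends to the identity in the charts $x_i$. Therefore $v_a=Pv_a'+o(1)$, and
$$w_a:=v_a-v_a'=(I-P)v_a+o(1).$$
The $v_a$ subconverge to an orthonormal basis. The map $I-P$ is twice an orthogonal projection, of rank at least $3$ by Lemma 5. Hence
$$\sum_a|w_a|^2\ge12-o(1),\qquad\sum_a\langle w_a,u'\rangle^2\le4+o(1).$$

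Near $(p,p)$ we can write $s(y,y')^2=\langle Q(y,y')(y-y'),\,y-y'\rangle$, with $Q$ smooth and $Q(p,p)=I$. The endpoint curves have bounded coordinate accelerations. So $s_a'=-\langle w_a,u'\rangle+o(1)$ and $(s_a^2/2)''=|w_a|^2+o(1)$. It follows that
$$\sum_a(s_a^{-1/2})''=s^{-5/2}\sum_a\Big(\tfrac54(s_a')^2-\tfrac12(s_a^2/2)''\Big)\le s^{-5/2}\big(5-6+o(1)\big).$$
This proves (6).

**Step 5: conclusion.** If $H(p)>0$, then (5) and (6) give $0\le-H(p)+o(1)-(1-o(1))T$, which is false for large $i$. If $H(p)=0$, then $p\in K$. In that case (2), (5) and (6) give $0\le-(\ell+T)+o(\ell+T)$, which is also false. ∎

## 5. Proof of Theorem 2

**Step 1: an extension with bounded Ricci curvature.** Let $(h_i,A_i)$ be the Cauchy data of $M_i$. Near $Y$ write $g_i=dt^2+h_{i,t}$ with $t\le0$. For a metric of this form, the Einstein equation gives
$$\ddot h=2\,\mathrm{Ric}(h)-2\lambda h+\dot h\,h^{-1}\dot h-\tfrac12(\operatorname{tr}_h\dot h)\,\dot h,\qquad\dot h|_{t=0}=2A.\tag{7}$$
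Differentiating (7) repeatedly shows that each derivative of $h_{i,t}$ at $t=0$ is bounded independently of $i$. In particular, each $|\nabla^k\mathrm{Rm}|$ is uniformly bounded on $Y$.

For $t\ge0$ put
$$k_{i,t}=h_i+\chi(t)\,(2tA_i+\kappa t^2h_i).$$
Here $\kappa$ is a constant with $m\kappa-2|A_i|^2\ge2$ for all $i$. The fixed cutoff $\chi$ equals $1$ near $0$, and its support is so small that $k_{i,t}\ge h_i/2$.

The slices of $dt^2+k_{i,t}$ have mean curvature $H_i(t)=\frac12\operatorname{tr}(k_{i,t}^{-1}\dot k_{i,t})$, and $\partial_tH_i(0)=m\kappa-2|A_i|^2$. So $H_i(t)\ge H_i(0)+t$ on a fixed interval. Since $H_i(0)\to H\ge0$, there are positive numbers $\delta_i\to0$ with $H_i(\delta_i)>0$ on $Y$ for large $i$.

Extend $h_{i,t}$ smoothly, in any way, to small $t>0$. Then $h_{i,t}-k_{i,t}=t^2q_{i,t}$, where $q_{i,t}$ is smooth and $q_{i,0}$ is uniformly bounded by (7). Let $\zeta$ be a cutoff supported in $[0,1)$ and equal to $1$ near $0$. Put
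$$\hat h_{i,t}=k_{i,t}+\zeta(t/\eta_i)\,t^2q_{i,t}.$$
If $\eta_i<\delta_i$ is small enough, depending on $i$, the last term tends to $0$ in $C^1$ and is uniformly bounded in $C^2$.

Let $N_i=M_i\cup(Y\times[0,\infty))$, with the metric $dt^2+\hat h_{i,t}$ on the end. This manifold is smooth and complete. Its curvature is uniformly bounded on the end, so its Ricci curvature is uniformly bounded everywhere.

The embeddings $\phi_i(y,t)=(y,t+\delta_i)$, $0\le t\le1$, are as in §3, and their mean curvature at $t=0$ is positive. Pass to a convergent subsequence. The inclusions of $\partial M_i$ also converge to $\iota|_Y$. By Proposition 7, either $B=\emptyset$, or $B=Y$ and $H\equiv0$.

**Step 2: if $B=Y$, then $\operatorname{vol}(M_i)\to0$.** By the Heintze–Karcher comparison [HK], it suffices to show that the inradius of $M_i$ tends to $0$.

Suppose it does not. Then shortest segments to $\partial M_i$ of a fixed positive length subconverge to a segment starting at some point $\iota(p)$. Along this segment, the distance to $\iota(Y\times[0,1])$ grows at unit speed. Let $(Z,j)$ be a tangent cone at $\iota(p)$, realised as a blow-up. The segment gives a point of $Z$ at distance $1$ from $j(\overline{\mathbb H})$. This point is also at distance $1$ from $j'(\overline{\mathbb H})$, where $j'$ is the corresponding limit map at any other $q$ with $\iota(q)=\iota(p)$.

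If $\iota(p)$ is singular, then so is the vertex $j(0,0)$ of the cone $Z$. The blow-up then has type II with $L=0$, so $j(\overline{\mathbb H})=Z$.

If $\iota(p)$ is regular, then $Z=\mathbb R^n$, and a point $q\ne p$ as above exists because $p\in B$. The sets $j(\mathbb H)$ and $j'(\mathbb H)$ are half-spaces with a common boundary point. They are disjoint because the $\phi_i$ are embeddings. So their closures cover $Z$.

Both cases are contradictory, which proves the assertion of this step. Under the hypotheses of Theorem 2, we conclude that $B=\emptyset$.

**Step 3: the curvature bound.** Now $\iota(Y)$ is a compact subset of $\mathcal R$. Fix $q>n$. By (F1), a neighbourhood of $Y$ in $N_i$ of fixed width is covered by harmonic charts of fixed size, in which the metrics are bounded in $W^{2,q}$. In particular $\|\mathrm{Rm}\|_{L^q}\le C$ there.

In $M_i$, the Einstein condition gives $\Delta|\mathrm{Rm}|\ge-C|\mathrm{Rm}|^2$ wherever $\mathrm{Rm}\neq0$. Let $C'$ be larger than the curvature bound on the end, and put $w=(|\mathrm{Rm}|-C')_+$. This function is Lipschitz and is supported in the interior of $M_i$. So $\Delta w\ge-C|\mathrm{Rm}|^2$ weakly on all of $N_i$. The local maximum principle [GT, Theorem 8.17] gives, on smaller charts,
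$$\sup w\le C\big(\|w\|_{L^2}+\|\,|\mathrm{Rm}|^2\|_{L^{q/2}}\big)\le C.$$
Thus $|\mathrm{Rm}|$ is uniformly bounded on a neighbourhood of $Y$ of fixed width. By [CGT] and the lower volume bound, the injectivity radius of $N_i$ along $Y$ is bounded below.

**Step 4: the collar.** Put $e_i(y,t)=\exp_y(t\nu)$. By the Jacobi equation there is $r_1>0$ such that $e_i$ is an immersion on $Y\times[-r_1,r_1]$, with $e_i^*g_i$ uniformly equivalent to $dt^2+h$ and with $\nabla^2t$ uniformly bounded.

A local isometry commutes with exponential maps. So the injectivity radius bound shows that $e_i$ is injective on a ball of fixed radius around each point $(y,0)$.

Suppose that $e_i(y_i,t_i)=e_i(y_i',t_i')$ for distinct points with $t_i,t_i'\to0$. Then subsequential limits of $y_i$ and $y_i'$ have the same image under $\iota$. They coincide because $B=\emptyset$, and this contradicts the local injectivity. So $e_i$ embeds $Y\times[-2r,2r]$ for some fixed $r>0$, and it maps $Y\times[-2r,0]$ into $M_i$.

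We have shown that every subsequence has a further subsequence with a uniform collar and a uniform curvature bound on it. Hence the whole sequence has these properties.

**Step 5: higher derivatives.** Suppose that $\mathrm{Rm},\dots,\nabla^k\mathrm{Rm}$ are uniformly bounded on $Y\times[-r',0]$, where $r'>r$. Choose $r''\in(r,r')$. Let $\eta(t)$ be a cutoff that vanishes near $-r'$ and equals $1$ on $[-r'',0]$.

Einstein metrics satisfy $\Delta\nabla^l\mathrm{Rm}=\sum_a\nabla^a\mathrm{Rm}*\nabla^{l-a}\mathrm{Rm}$. For a large fixed constant $\beta$, it follows that
$$F=\eta^2|\nabla^{k+1}\mathrm{Rm}|^2+\beta|\nabla^k\mathrm{Rm}|^2\qquad\text{satisfies}\qquad\Delta F\ge|\nabla^{k+1}\mathrm{Rm}|^2-C.$$
So $F$ is uniformly bounded at an interior maximum. It is bounded at $t=-r'$ by assumption, and at $t=0$ by Step 1. By induction, all derivatives of the curvature are uniformly bounded on $Y\times[-r,0]$.

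Together with the bounds on the Cauchy data, this bounds all derivatives of the metrics in normal collar coordinates, by differentiating the Jacobi equation (see [Sc]). Precompactness follows from the Arzelà–Ascoli theorem. ∎

## 6. Uniqueness

Analytic continuation of an isometry along a path may run into the boundary or the singular set of the target. We therefore continue through the level sets of the distance to the boundary.

Let $X$ be a compact length space that is a smooth manifold near its boundary $Y$. Put $\rho=d(\cdot,Y)$ and $U_r=\{\rho<r\}$. For $0<R\le\infty$, call $X$ *$R$-admissible* if $H>0$ on $Y$ and $U_R$ is an Einstein orbifold with $\lambda\ge0$ and isolated singular points.

Let $x\in X$ with $0<r=\rho(x)<R$. Let $\pi$ be an orbifold chart at $x$, with centre $\tilde x$ and group $\Gamma$, which may be trivial. Write $\tilde B_\varepsilon$ for the ball of radius $\varepsilon$ about $\tilde x$, and put $\tilde\rho=\rho\circ\pi$. Let $V$ be the set of unit vectors at $\tilde x$ tangent to lifts of shortest paths from $x$ to $Y$.

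**Lemma 8.** *Let $X$ be $R$-admissible, and let $x$ be as above.*

1. *For each $v\in V$ there is a smooth function $b_v\ge\tilde\rho$ near $\tilde x$ such that, at $\tilde x$, we have $b_v=r$, $\nabla b_v=-v$ and $\operatorname{tr}_{v^\perp}\nabla^2b_v<0$.*
2. *For small $\varepsilon$, a single component $O$ of $\{\tilde\rho<r\}\cap\tilde B_\varepsilon$ contains all points of $\{\tilde\rho<r\}$ that are sufficiently close to $\tilde x$.*

*Proof.* (1) Let $c:[0,r]\to X$ be the shortest path corresponding to $v$. Shortest paths do not pass through orbifold points, so $c$ is in the smooth part for $t>0$. For a small vector $\xi=\xi^\perp+\beta v$ at $\tilde x$, deform $c$, smoothly in $\xi$, to a path from $\pi(\exp\xi)$ to $Y$. Take the variation field to be $E(t)+\beta(1-t/r)\dot c(t)$, where $E$ is parallel and $E(0)=\xi^\perp$. Near $x$ the deformation is made in the chart.

Let $b_v(\exp\xi)$ be the length of the deformed path. The variation formulas give $\nabla b_v=-v$ and $\operatorname{tr}_{v^\perp}\nabla^2b_v=-H(c(r))-\lambda r<0$.

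(2) Near $\tilde x$, the set $\{b_v<r\}$ is one side of a smooth hypersurface. It lies in $\{\tilde\rho<r\}$ and contains $\exp(tv)$ for small $t>0$.

For $v,w\in V$, the sets $\{b_v<r\}$ and $\{b_w<r\}$ meet arbitrarily close to $\tilde x$. This is clear if $w\ne-v$. If $w=-v$, we argue as in [Liu, Proposition 3.5]. The set $\{b_v=b_w\}$ is a hypersurface tangent to $v^\perp$. The function $b_v+b_w$ has a critical point at $\tilde x$, and its Hessian has negative trace on $v^\perp$. So $b_v=b_w<r$ at points arbitrarily close to $\tilde x$.

Hence all the segments $\{\exp(tv):0<t<\varepsilon\}$, $v\in V$, lie in one component $O$. Now let $x_k\to\tilde x$ with $\tilde\rho(x_k)<r$. Lifts of the initial parts of shortest paths from $\pi(x_k)$ to $Y$ stay in $\{\tilde\rho<r\}$, and they subconverge to one of these segments. Since $O$ is open, $x_k\in O$ for large $k$. ∎

**Proposition 9.** *Let $X$ and $X'$ be $R$-admissible, with the same Cauchy data. Then there is an isomorphism of Riemannian orbifolds $\Phi:U_R\to U_R'$ that is the identity on $Y$. It satisfies $\rho'\circ\Phi=\rho$.*

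*Proof.* Such an isomorphism $U_r\to U_r'$ exists for small $r$, by (F5). Whenever it exists, it is unique and preserves the distance to $Y$. So there is a largest $r\le R$ for which it exists. Suppose that $r<R$.

Let $\rho(x)=r$, and let $c$ be a shortest path from $Y$ to $x$. The path $\Phi\circ c$ ends at a point $x'$ with $\rho'(x')=r$. Take charts $\pi,\pi'$ at $x,x'$, with groups $\Gamma,\Gamma'$, and lift the final parts of the two paths. Choose corresponding points $z,z'$ on the lifts, very close to $\tilde x,\tilde x'$.

The germ of $\Phi$ lifts to an isometric germ taking $z$ to $z'$ and the first lifted path to the second. The metrics are analytic in normal coordinates at $z$ and $z'$. So this germ extends to an isometry $\tilde\Phi$ between balls whose radius does not depend on how close $z$ is to $\tilde x$. Following the geodesics shows that $\tilde\Phi(\tilde x)=\tilde x'$. Restrict $\tilde\Phi$ to a small ball $\tilde B_\varepsilon$ that contains $z$.

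The local isometries $\pi'\tilde\Phi$ and $\Phi\pi$ agree near $z$, so they agree on the connected set $O$. By Lemma 8(2), after shrinking $\varepsilon$ they agree on all of $\{\tilde\rho<r\}\cap\tilde B_\varepsilon$.

This set is $\Gamma$-invariant. So for $\gamma\in\Gamma$ we have $\pi'\tilde\Phi\gamma=\pi'\tilde\Phi$ on an open set, and hence $\tilde\Phi\gamma\tilde\Phi^{-1}\in\Gamma'$. Exchanging the roles of $X$ and $X'$ gives $\tilde\Phi\Gamma\tilde\Phi^{-1}=\Gamma'$. Therefore $\tilde\Phi$ descends to an isomorphism
$$\Phi_x:B(x,\varepsilon_x)\to B(x',\varepsilon_x)$$
that agrees with $\Phi$ on $U_r\cap B(x,\varepsilon_x)$.

These maps are compatible on the balls $B(x,\varepsilon_x/3)$. Indeed, suppose that two such balls meet, with $\varepsilon_{x_2}\le\varepsilon_{x_1}$. Then both maps are defined on $B(x_2,\varepsilon_{x_2}/3)$. They agree on its nonempty intersection with $U_r$, and hence on the whole ball.

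So $\Phi$ extends to a local isomorphism on a neighbourhood of $\{\rho\le r\}$. By compactness, this neighbourhood contains $U_{r+\eta}$ for some $\eta>0$. The same holds for $\Phi^{-1}$. Neither extension increases the distance to $Y$, so they map $U_{r+\eta}$ and $U'_{r+\eta}$ into each other. Their compositions are the identity near $Y$, and therefore everywhere. This contradicts the maximality of $r$. ∎

## 7. Proofs of Theorems 3 and 1

### Proof of Theorem 3(1)

By Theorem 2, we may assume that the metrics converge smoothly on $Y\times[-r,0]$. As in (2), choose $\varphi>0$ with $\Delta_h\varphi>0$ on $\{H=0\}$. In the limit metric, the graph $Y'=\{t=-\tau\varphi\}$ has mean curvature
$$H+\tau\big(\Delta_h\varphi+(|A|^2+\lambda)\varphi\big)+O(\tau^2).$$
This is strictly positive for a small fixed $\tau>0$.

So for large $i$, the hypersurface $Y'\subset M_i$ has mean curvature at least some $c>0$. Since $\mathrm{Ric}\ge0$, the region it encloses has inradius at most $(n-1)/c$ [Liu, Proposition 3.2]. Hence the $M_i$ have uniformly bounded diameter.

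Let $N$ be the limit of the extensions $N_i$ of §5. Let $X\subset N$ be the limit of the subsets $M_i$, with its intrinsic metric. By §5, the singular set $S$ of $N$ lies in $X$, at positive distance from $Y$. It has dimension at most $n-4$ by (F3).

The convergence is smooth on the collar by Theorem 2, and on the rest of $X\setminus S$ by (F1). Patching the collar coordinates with the interior charts in the usual way gives the embeddings $\psi_i$. Because of the uniform collar, the ratio of the distances of $M_i$ and $N_i$ tends to $1$ at small scales, uniformly in $i$. So the intrinsic distances also converge. ∎

In the next two proofs we compare two spaces with Cauchy data $(h,A)$. By (F5) they have isometric collars. We take $\tau$ so small that $Y'$ lies in this common collar, and we remove the region between $Y$ and $Y'$ from both spaces. This reduces each comparison to the case $H>0$.

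### Proof of Theorem 3(3)

By (F4), every subsequential limit $X$ is an orbifold filling with Cauchy data $(h,A)$. By Proposition 9 with $R=\infty$, there is only one such orbifold filling, up to isomorphism fixing $Y$. So the whole sequence converges. ∎

### Proof of Theorem 3(2)

Let $X$ be a subsequential limit. It suffices to prove that $S=\emptyset$, because Proposition 9 then identifies $X$ with $M$.

Suppose that $S\neq\emptyset$. Let $x\in S$ minimise $\rho$ on $S$, and put $R=\rho(x)$. Proposition 9 gives an isometry $\Phi$ from $U_R\subset X\setminus S$ onto $U_R'\subset M$. Let $c$ be a shortest path from the boundary to $x$, and let $x'\in M$ be the endpoint of $\Phi\circ c$.

Apply Lemma 8(1) in $M$ at $x'$, with $v$ the direction of the reversed path $\Phi\circ c$. Put $b=b_v+\eta\,d(\cdot,x')^2$ for a small $\eta>0$. Near $x'$, the set $\{b\le R\}$ is contained in $U_R'\cup\{x'\}$.

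Choose a smoothly embedded closed ball $D\subset U'_R\cup\{x'\}$ that coincides with $\{b\le R\}$ near $x'$, and put $\Sigma=\partial D$. With respect to the normal pointing into $D$, the mean curvature of $\Sigma$ at $x'$ is $-\operatorname{tr}_{v^\perp}\nabla^2b>0$.

Let $e:\Sigma\times[0,2t_0]\to D$ be a normal collar. Define embeddings of $\Sigma\times[0,t_0]$ into $N_i$ by
$$\phi_i(y,t)=\psi_i\big(\Phi^{-1}(e(y,t+\delta_i))\big).$$
If $\delta_i\downarrow0$ slowly enough, these are well defined, and $\phi_i^*g_i$ converges smoothly to $e^*g_M$. So we are in the setting of §3, with $\Sigma$ in place of $Y$.

The limit map equals $\Phi^{-1}$ on $\Sigma\setminus\{x'\}$. By continuity along $c$, it sends $x'$ to $x$. So the bad set is exactly $\{x'\}$. The mean curvatures are positive on a fixed neighbourhood of $x'$ for large $i$. This contradicts Proposition 7. ∎

### Proof of Theorem 1

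The metrics of the $\boldsymbol\omega_i$ are Ricci-flat, and their Cauchy data converge smoothly. By Theorem 3(3), they converge to the unique orbifold filling $(X,g)$ with the limiting Cauchy data.

The forms $\psi_i^*\boldsymbol\omega_i$ are parallel and have constant norm. So they subconverge smoothly on $X\setminus S$ to a hyperkähler triple $\boldsymbol\omega$ for $g$, with $\boldsymbol\omega|_Y=\boldsymbol\gamma$. In each orbifold chart the lifted triple is parallel, so it extends smoothly over the centre. It is invariant under the local group, which therefore lies in $SU(2)$.

Along $Y$, a self-dual form is determined by its restriction to $TY$. A parallel form is determined by its value at one point. So $\boldsymbol\omega$ is determined by $g$ and $\boldsymbol\gamma$. This proves (1) and (2). The first assertion of (3) follows from (1) and (2).

For the last assertion we use [Liu, Proposition 4.14], which rests on Kronheimer's classification of ALE spaces. It states the following for a hyperkähler 4-manifold. Suppose that $B(z,5)$ is relatively compact, that $\operatorname{vol}B(z,1)\ge v$, that $\int_{B(z,3)}|\mathrm{Rm}|^2\le E$, and that $|\int_C\boldsymbol\omega|\ge a$ for every class $C$ of square $-2$ in $B(z,3)$. Then $|\mathrm{Rm}|$ is bounded on $B(z,1)$ in terms of $v$, $E$ and $a$.

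Suppose that $z\in S$, and take points $z_i\in X_i$ converging to $z$. They stay a definite distance from the boundary. After a fixed rescaling, the proposition applies at $z_i$: the volume bound follows from Bishop–Gromov comparison in $N_i$, and the energy bound is (F4). So the curvature is uniformly bounded near $z_i$, and $z$ is regular. This contradiction shows that $S=\emptyset$. ∎

## References

[An1] M. T. Anderson, *Ricci curvature bounds and Einstein metrics on compact manifolds*, J. Amer. Math. Soc. 2 (1989).

[An2] M. T. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[AH] M. T. Anderson, M. Herzlich, *Unique continuation results for Ricci curvature and applications*, J. Geom. Phys. 58 (2008); erratum, 60 (2010).

[AKKLT] M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas, M. Taylor, *Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem*, Invent. Math. 158 (2004).

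[AB] B. Andrews, P. Bryan, *Curvature bound for curve shortening flow via distance comparison and a direct proof of Grayson's theorem*, J. Reine Angew. Math. 653 (2011).

[BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).

[Bi] O. Biquard, *Continuation unique à partir de l'infini conforme pour les métriques d'Einstein*, Math. Res. Lett. 15 (2008).

[CC1], [CC2] J. Cheeger, T. H. Colding, *On the structure of spaces with Ricci curvature bounded below I, II*, J. Differential Geom. 46 (1997) and 54 (2000).

[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[ChN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).

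[CoN] T. H. Colding, A. Naber, *Sharp Hölder continuity of tangent cones for spaces with a lower Ricci curvature bound and applications*, Ann. of Math. 176 (2012).

[DK] D. DeTurck, J. Kazdan, *Some regularity theorems in Riemannian geometry*, Ann. Sci. École Norm. Sup. 14 (1981).

[FLS] J. Fine, J. D. Lotay, M. Singer, *The space of hyperkähler metrics on a 4-manifold with boundary*, Forum Math. Sigma 5 (2017), e6.

[GT] D. Gilbarg, N. Trudinger, *Elliptic partial differential equations of second order*, 2nd ed., Springer.

[HK] E. Heintze, H. Karcher, *A general comparison theorem with applications to volume estimates for submanifolds*, Ann. Sci. École Norm. Sup. 11 (1978).

[HY] Z. Huang, T. Yamaguchi, *Inradius collapsed manifolds with a lower Ricci curvature bound*, arXiv:2511.22081.

[Hu] G. Huisken, *A distance comparison principle for evolving curves*, Asian J. Math. 2 (1998).

[Kn] K. S. Knox, *A compactness theorem for Riemannian manifolds with boundary and applications*, arXiv:1211.6210.

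[Liu] H. Liu, *A compactness theorem for hyperkähler 4-manifolds with boundary*, Duke Math. J. 173 (2024), 1177–1225. Numbering follows arXiv:2202.07151.

[Sc] T. Schick, *Manifolds with boundary and of bounded geometry*, Math. Nachr. 223 (2001).

[Wo] J. Wong, *An extension procedure for manifolds with boundary*, Pacific J. Math. 235 (2008).

[YZ] T. Yamaguchi, Z. Zhang, *Limits of manifolds with boundary I, II*, arXiv:2406.00970 and arXiv:2504.05497.
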